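\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lm}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title{Complete fillings of quaternionic contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Biquard and Duchemin, a real analytic integrable quaternionic contact structure is the conformal infinity of a quaternionic-K\"ahler metric defined near the boundary, and the structures close to the canonical one on the sphere bound complete metrics on the ball. We prove that if a structure on a closed manifold of dimension $4m-1\geq 7$ has a complete filling, then so does every structure joined to it by a smooth path of integrable structures. The filling is unique. Neither smallness nor analyticity is assumed. In particular, the whole deformation class of the canonical structure on the $7$-sphere is filled by the $8$-ball. We also give deformation classes in which no structure has a filling.
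\end{abstract}

\maketitle

\section{Introduction}

We study the global version of a boundary problem for quaternionic-K\"ahler metrics. For Einstein metrics on the ball, Graham and Lee \cite{Gra91} solved the corresponding problem near the round conformal structure. Far from it the question becomes one of compactness, see Anderson \cite{And08}. For selfdual Einstein metrics in dimension $4$, every analytic boundary has a local solution \cite{LeB82}, but there are obstructions to a global one even near the round sphere \cite{Biq02}.

In dimension $4m\geq 8$, the model is the quaternionic hyperbolic metric on the ball $B^{4m}$, with sectional curvatures between $-4$ and $-1$. All our quaternionic-K\"ahler metrics are normalized like this one, by $\Ric=-4(m+2)g$. The conformal infinity of the model is the Hopf distribution $H^{can}$ on $\mathbb{S}^{4m-1}$, which is an example of the following structure \cite{Biq00,Duc06}.

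\begin{defi}
A quaternionic contact structure on $N^{4m-1}$ is a distribution $H$ of codimension $3$, locally the kernel of $1$-forms $\eta_1,\eta_2,\eta_3$ such that $d\eta_a|_H=g_H(I_a\cdot,\cdot)$ for a metric $g_H$ and a quaternionic structure $(I_a)$ on $H$. It is integrable if there are vector fields $\xi_a$ with
$$\eta_a(\xi_b)=\delta_{ab},\qquad i_{\xi_a}d\eta_b|_H=-i_{\xi_b}d\eta_a|_H .$$
\end{defi}

The conformal class of $g_H$ is determined by $H$, and the span of the $\xi_a$ by $g_H$. Integrability is automatic for $m\geq3$.

\begin{defi}
A quaternionic-K\"ahler metric $g$ on $N\times(0,\rho_0)$ is asymptotically hyperbolic (AHQK), with conformal infinity $H$, if $\rho^2g$ is smooth up to $\rho=0$ and
$$4g\sim\frac{1}{\rho^2}(d\rho^2+\eta_1^2+\eta_2^2+\eta_3^2)+\frac1\rho\, g_H\quad\text{as }\rho\to0 .$$
If $N$ is closed, a filling of $H$ is a compact connected manifold $M$ with boundary $N$, together with a quaternionic-K\"ahler metric on its interior which has this form on a collar. Such a metric is complete.
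\end{defi}

The main theorem of Duchemin \cite{Duc06} says that a real analytic structure in dimension $7$ is the conformal infinity of a germ of AHQK metric, with $\rho^2g$ analytic, exactly when it is integrable, and that the germ is then unique. Higher dimensions had been treated by Biquard \cite{Biq00}. These theorems do not say whether the germ closes up to a filling. LeBrun \cite{LeB91} constructed an infinite dimensional family of fillings by the ball. The general existence result is perturbative: the integrable structures close enough to $H^{can}$ are filled by the ball (\cite{Biq02} and \cite[Corollary 1.1]{Duc06}).

Here we remove the closeness assumption, and we allow any filling in place of the hyperbolic ball.

\begin{thm}\label{main}
Let $N$ be a closed connected manifold of dimension $4m-1\geq7$, and let $(H_t)_{t\in[0,1]}$ be a smooth path of smooth integrable quaternionic contact structures on $N$. If $H_0$ has a filling $(M,g_0)$, then every $H_t$ has a filling $(M,g_t)$ on the same manifold, and so does every integrable structure sufficiently $C^\infty$-close to one of the $H_t$.

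Each of these structures has only one filling, up to an isometry inducing the identity on $N$. When the structure is real analytic, the filling extends the germ of \cite{Biq00,Duc06}.
\end{thm}

We say that two integrable structures are in the same deformation class if they are joined by a smooth path of integrable structures.

\begin{cor}\label{sphere}
Every structure on $\mathbb{S}^7$ in the deformation class of $H^{can}$ is the conformal infinity of a unique complete AHQK metric on $B^8$. The same holds for $\mathbb{S}^{4m-1}$ and $B^{4m}$.
\end{cor}

One might hope that every integrable structure on a closed manifold has a filling. This is false, and by the theorem it fails on whole deformation classes.

\begin{cor}\label{sasaki}
Let $N$ be a closed connected $3$-Sasakian manifold of dimension at least $7$, other than the round sphere. No structure in the deformation class of its quaternionic contact structure has a filling.
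\end{cor}

The proof is a continuity method and uses no twistor space. In section 2 we describe the metric by an $SO(3)$-connection, as Fine \cite{Fin11} does in dimension $4$. The linearized equation belongs to a complex of Salamon \cite{Sal86}, for which we derive Weitzenb\"ock formulas. Unweighted formulas of this kind were used on compact manifolds by Horan \cite{Hor95} and Homma \cite{Hom06}, and we insert convex weights in the manner of H\"ormander.

In section 3 we bound the curvature wherever the metric is not collapsed. The mechanism is related to Biquard's obstruction to desingularization in dimension $4$ \cite{Biq13}. Section 4 shows that the boundary controls a collar of definite size. We use a Carleman estimate for an elliptic equation coupled to a transport equation, as in \cite{Biq08}.

Section 5 treats small deformations. The remaining danger is that the interior becomes infinitely deep along the path. In section 6 we exclude this by a differential inequality for the trace of the heat kernel, and we finish the proofs.

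\section{The deformation complex}

Throughout, $(a,b,c)$ is a cyclic permutation of $(1,2,3)$, $\Delta=-\nabla^*\nabla$, and $\|\cdot\|$ is the $L^2$ norm.

\subsection{Metrics and connections}
Let $V$ be an oriented Euclidean bundle of rank $3$ on a manifold of dimension $4m$. The curvature of a metric connection $A$ on $V$ is the $V$-valued $2$-form $F_A$ with components $dA_a+A_b\wedge A_c$. Let $\cO\subset\Lambda^2T^*\otimes V$ be the bundle of triples $\omega_a=g(I_a\cdot,\cdot)$, where $g$ is a metric and $(I_a)$ an orthogonal quaternionic structure. Its fibres are orbits $GL(4m,\R)/Sp(m)$.

A section $\omega$ of $\cO$ determines $g$ and the $I_a$. Locally it gives $T^*_{\mathbb C}=E\otimes S$ and $V_{\mathbb C}=S^2$, where $E$ and $S$ are the standard representations of $Sp(m)$ and $Sp(1)$, and $S^p$ is the $p$-th symmetric power of $S$. On the quaternionic bundle of a quaternionic-K\"ahler metric, the Levi-Civita connection satisfies $F_A=4\omega$. Conversely:

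\begin{lm}\label{conn}
Let $\omega$ be a section of $\cO$ and $n=F_A-4\omega$. If $n=0$, then $g$ is quaternionic-K\"ahler, with curvature $\sR=\sR_{\mathbb H}+W$, where $\sR_{\mathbb H}$ is the hyperbolic curvature tensor and $W\in \mathrm{Sym}^4E$. In general, $\nabla\omega$ and the failure of $\sR$ to have this form are universal expressions in the $2$-jet of $n$, which vanish with it.
\end{lm}

\begin{proof}
Take a frame of $V$ in which $A$ vanishes at a given point. Suppose that the three $d\omega_a$ vanish there. So does the Nijenhuis tensor of $I_a$, since $\omega_b+i\omega_c$ is nondegenerate of type $(2,0)$, and hence so does $\nabla\omega_a$. This is Hitchin's argument \cite{Hit87}. It shows that $\nabla\omega$ is a universal linear function of $d_A\omega=-\frac14d_An$. By the Ricci identity, $\sR-\sR_{\mathbb H}$ annihilates $\omega$ up to terms linear in $n$ and $\nabla^2\omega$. The curvature tensors annihilating $\omega$ are those with values in $\mathfrak{sp}(m)$. They form $\mathrm{Sym}^4E$ and are Ricci-flat.
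\end{proof}

These metrics are Einstein, hence analytic in harmonic coordinates. When we construct one with finite differentiability, we pass to these coordinates without comment.

Let $\pi$ be the projection of $\Lambda^qT^*\otimes V$ onto its component of highest $Sp(1)$-weight,
$$\cA^q=\Lambda^qE\otimes S^{q+2}.$$
The kernel of $\pi$ is stable under exterior multiplication. In degree $1$ it consists of the $i_X\omega$. In degree $2$ it is the tangent space $\mathfrak{gl}(4m,\R)/\mathfrak{sp}(m)$ to the orbit: this space contains only $S^0$ and $S^2$, and it has the right dimension. Therefore $\pi d_A\omega=0$ for every $\omega$ and $A$, and the Bianchi identity gives
\begin{equation}\label{bianchi}
\pi d_An=0 .
\end{equation}
Put $D=\pi d_A:\Gamma(\cA^q)\to\Gamma(\cA^{q+1})$. If $n=0$, then $\pi$ is parallel, so $\pi d_A$ kills the sections of $\ker\pi$. Since multiplication by $F_A$ does not raise the weight, $D^2=0$.

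\subsection{Weitzenb\"ock formulas}
Assume $n=0$. Choose unitary symplectic bases $(\e^\alpha)$ of $E$ and $(x^1,x^2)$ of $S$, and let $Z_{\alpha i}$ be the unitary frame dual to $\e^\alpha\otimes x^i$. We regard $\Lambda^qE\otimes S^p$ as a space of polynomials in the odd variables $\e^\alpha$ and the even variables $x^i$. We norm it so that the derivations $\iota_\alpha$, $\partial_i$ are adjoint to the multiplications. On $\cA^q$ this is a constant multiple of the usual norm. With summation over repeated indices,
$$D=\e^\alpha x^i\nabla_{Z_{\alpha i}} .$$
Let $L=\frac12J_{\alpha\beta}\e^\alpha\e^\beta$ be multiplication by the symplectic form.

A given real unit covector can be written $(\e^1\otimes x^1+\e^2\otimes x^2)/\sqrt2$. The symbol of $D$ is then $\sigma/\sqrt2$, where
\begin{equation}\label{symbol}
\sigma=\e^1x^1+\e^2x^2,\qquad \sigma\sigma^*+\sigma^*\sigma=p+2-\nu ,
\end{equation}
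and $\nu\in\{0,1,2\}$ is the degree in $\e^1,\e^2$. So the complex is elliptic.

The curvature acts by
\begin{multline}\label{curv}
\sR(Z_{\alpha i},\bar Z_{\beta j})=\delta_{\alpha\beta}(4x^j\partial_i-2p\,\delta_{ij})\\
+\delta_{ij}(2\e^\beta\iota_\alpha-2J_{\alpha\gamma}J_{\beta\mu}\e^\gamma\iota_\mu+W_{\alpha\bar\beta}).
\end{multline}
The form of the terms is forced by invariance, and the constants by $F_A=4\omega$ and the value of $\Ric$. The tensor $W$ will never contribute, because $\mathrm{Sym}^4E$ does not occur in $\mathrm{End}(\Lambda^qE)$.

For a function $\psi$ we write $D_\psi=e^\psi De^{-\psi}$.

\begin{lm}\label{weitz}
The following hold for compactly supported sections.
\begin{itemize}
\item[(i)] On $\Lambda^qE\otimes S^p$ with $p\geq1$, one has $\nabla^*\nabla\geq4m(p+2)$.
\item[(ii)] On $\cA^1$,
$$\tfrac25D^*D+\tfrac1{10}D^*LL^*D+\tfrac12DD^*=\nabla^*\nabla+4m-16 .$$
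\item[(iii)] Suppose that, near its support, $\psi=\chi(r)$ with $\chi'\geq0$ and $0\leq\chi''\leq1$, where $|dr|=1$ and $\nabla^2r$ is sufficiently close to
$$\mathsf h=g-dr^2+\textstyle\sum_a(I_adr)^2 .$$
Then $\|D_\psi u\|^2+\|D_\psi^*u\|^2\geq31\|u\|^2$ on $\cA^2$.
\end{itemize}
\end{lm}

\begin{proof}
Put $P_{\alpha i}=e^\psi\nabla_{Z_{\alpha i}}e^{-\psi}$, $U_\alpha=\partial_jP^*_{\alpha j}$ and $Y_i=\e^\alpha P_{\alpha i}$. The commutation rules give
$$D_\psi D_\psi^*+D_\psi^*D_\psi=U^*U+Y^*Y+\iota_\beta\e^\alpha x^i\partial_j\,[P^*_{\beta j},P_{\alpha i}],$$
and the commutator is $(\sR+2\nabla^2\psi)(Z_{\alpha i},\bar Z_{\beta j})$. We have
\begin{gather*}
x^i\partial_j(4x^j\partial_i-2p\,\delta_{ij})=2p(p+2),\qquad \iota_\alpha\e^\alpha=2m-q,\\
\iota_\beta\e^\alpha\e^\beta\iota_\alpha=-q(2m-q),\qquad J_{\alpha\gamma}J_{\beta\mu}\iota_\beta\e^\alpha\e^\gamma\iota_\mu=2q-4LL^* .
\end{gather*}
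Write $\cL(h)=h(Z_{\alpha i},\bar Z_{\beta j})\iota_\beta\e^\alpha x^i\partial_j$. For $p=q+2$ we obtain
\begin{equation}\label{basic}
D_\psi D_\psi^*+D_\psi^*D_\psi=U^*U+Y^*Y+4p(4m-3q+2LL^*)+2\cL(\nabla^2\psi).
\end{equation}

(i) Take $\psi=0$. The symmetric part of $\sum_\alpha Z_{\alpha i}\otimes\bar Z_{\alpha j}$ is $\frac12\delta_{ij}g^{-1}$. With (\ref{curv}) this gives $U^*U=\frac p2\nabla^*\nabla-2mp(p+2)$.

(ii) Decompose $\cA^1$ into the part $\nu=0$, the image of $\sigma$, and the kernel of $\sigma^*$ in the part $\nu=1$. By (\ref{symbol}), the symbol of the left side on these parts is
$$\tfrac25\cdot\tfrac52,\qquad \tfrac12\cdot2,\qquad \tfrac25\cdot2+\tfrac1{10}\cdot2 ,$$
so it is the identity. The left side therefore differs from $\nabla^*\nabla$ by an invariant term linear in the curvature, which is a constant $c$ by Schur's lemma.

To find $c$ we test on $Df$, with $f\in\Gamma(\cA^0)$. Formula (\ref{basic}) and the proof of (i) give $D^*Df=2\nabla^*\nabla f+16mf$. The Ricci identity gives
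\begin{align*}
\nabla^*\nabla Df-D\nabla^*\nabla f&=4(m+2)Df+2\e^\alpha x^i(4x^j\partial_i-4\delta_{ij})\nabla_{Z_{\alpha j}}f\\
&=(4m+16)Df .
\end{align*}
Hence $c=8m-(4m+16)$.

(iii) Adapt the bases to $dr$. Then $2\cL(dr^2)=p-\sigma\sigma^*$. This lies between $-1$ and $p$, and it vanishes when $\nu=2$. Also
$$\cL(g)=p(2m-q),\qquad \cL\big(dr^2+\textstyle\sum_a(I_adr)^2\big)=p(2-\nu).$$
So $\cL(\mathsf h)\geq p(2m-q)\geq8$, and $2\cL(\nabla^2\psi)\geq-\chi''\geq-1$. The curvature term in (\ref{basic}) is at least $16(4m-6)\geq32$.
\end{proof}

\section{A curvature bound}

The following estimate will be used both near the boundary and in the interior.

\begin{prop}\label{bound}
On a complete quaternionic-K\"ahler manifold of dimension $4m$, if $\vol B(x,1)\geq v>0$, then $|\sR|(x)\leq C(m,v)$.
\end{prop}

Volume comparison and the Einstein equation then bound all the derivatives of $\sR$ at bounded distance from $x$.

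\subsection{Exact hyperk\"ahler manifolds}

\begin{lm}\label{exact}
Let $Y$ be a complete hyperk\"ahler manifold with Euclidean volume growth and quadratic curvature decay. If its three K\"ahler forms are exact, then $Y$ is Euclidean space.
\end{lm}

\begin{proof}
In dimension $4$, $Y$ is ALE \cite{BKN89}, and the periods of a nonflat ALE space do not all vanish \cite{Kro89}.

In higher dimension, a theorem of Sun and Zhang \cite[Theorem 1.2]{SZ23} says that a Calabi--Yau manifold with this volume growth and curvature decay is asymptotic to a K\"ahler cone at a polynomial rate, with all derivatives. We apply it to each $I_a$. Let $\varrho$ be a radius function. On such a manifold, Conlon and Hein \cite[Theorem 3.11 and Corollary 3.9]{CH13} prove two facts. For small $\delta>0$, an exact real $(1,1)$-form which is $O(\varrho^{-\delta})$ with derivatives is $i\partial\bar\partial$ of a function which is $O(\varrho^{2-\delta})$. A harmonic function which is $O(\varrho^{2-\delta})$ is pluriharmonic.

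The first fact gives a potential $u_a=\varrho^2/2+O(\varrho^{2-\delta})$ for $\omega_a$. The differences $u_a-u_b$ are harmonic, so by the second fact $u_1$ is a potential for all three forms. Then $\nabla^2u_1-g$ changes sign under $I_1$, $I_2$ and $I_1I_2$, so it vanishes. A complete manifold carrying a function with Hessian $g$ is Euclidean.
\end{proof}

\subsection{Blow-up limits}
Let $P$ be the bundle of oriented orthonormal frames of $V$, with connection forms $2\vartheta_a$ and metric $\hat g=g+\sum\vartheta_a^2$. The forms $\omega_a$ are globally defined on $P$, and
\begin{equation}\label{structure}
d\vartheta_a=2(\omega_a-\vartheta_b\wedge\vartheta_c).
\end{equation}
By O'Neill's formulas, $\vartheta_a$, $\omega_a$, the Ricci tensor of $\hat g$ and all their covariant derivatives have universal bounds. It suffices to bound the curvature of $\hat g$.

Let $\mathcal X$ be the class of pointed Gromov--Hausdorff limits of sequences $(P_i,\eps_i^{-2}\hat g_i,p_i)$, where $\eps_i\to0$ and the $\hat g_i$-unit balls about $p_i$ have volume bounded below. We use the following results of \cite{And90,CC96,CC97}.
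\begin{itemize}
\item A space $X\in\mathcal X$ has Euclidean volume growth and satisfies the splitting theorem. Linear functions on a Euclidean factor are local uniform limits of harmonic functions with bounded gradients.
\item Its tangent cones, at points or at infinity, are metric cones. By a diagonal argument they belong to $\mathcal X$.
\item The points with Euclidean tangent cone form an open Ricci-flat manifold $X_{reg}$, on which the convergence is smooth. Its complement has Hausdorff codimension at least $2$, and removing it does not change distances. Volumes converge.
\end{itemize}
The rescaled forms $\vartheta_a$ and $\omega_a$ subconverge to parallel forms on $X_{reg}$. A smooth member of $\mathcal X$ has finite fundamental group \cite{Li86}, so its parallel $1$-forms are exact and split off a Euclidean factor.

Suppose that Proposition \ref{bound} fails. Rescaling at points of almost maximal curvature gives a nonflat member of $\mathcal X$. Let $k$ be the largest integer such that some non-Euclidean member splits off $\R^k$.

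\begin{lm}\label{split}
Some smooth non-Euclidean member of $\mathcal X$ splits off $\R^k$.
\end{lm}

\begin{proof}
We may start from a singular member. Passing to a tangent cone, we may assume that $X=\R^k\times X'$ is a cone with singular vertex $p=\lim p_i$.

We first show that every parallel vector field on $X_{reg}$ is tangent to $\R^k$. Otherwise there is a unit one, $Z$, tangent to $X'$. It is the gradient of its scalar product with the Euler field, a $1$-Lipschitz function. Its flow preserves volume, so the trajectories meeting a ball of radius $s$ within a bounded time start in a set of volume $O(s^{\dim X-1})$. Hence almost every trajectory avoids the singular set. Such a trajectory is a line in $X'$, contrary to the choice of $k$. It follows that $\R^k=\R^3\oplus\mathbb H^l$, where $\R^3$ is vertical and $\mathbb H^l$ is stable under the $I_a$.

Let $z$ be an $I_1$-holomorphic linear function on $\mathbb H^l$, and let $w$ be the one with $\nabla w=\overline{I_2\nabla z}$. Thus $\omega_2(\nabla z,\nabla w)=|dz|^2=|dw|^2$. Take harmonic approximations $z_i,w_i$ on the rescaled balls $B(p_i,4)$, depending linearly on the function approximated. We show that these relations persist at every point near $p_i$.

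Let $\cG$ be the Dirichlet Green operator of a ball about $p_i$ of radius between $1$ and $4$. Laplacian comparison gives $\cG1\leq C$. Consider uniformly bounded functions with $\Delta f_i\geq b_i-b_i'$, where $b_i,b_i'\geq0$ and $\sup\cG b_i'\to0$. Then:
\begin{itemize}
\item[(a)] $\cG b_i\leq2\sup|f_i|+o(1)$, by the maximum principle;
\item[(b)] if $f_i\to0$ on $X_{reg}$, then $\sup f_i\leq o(1)$ on smaller balls, by the mean value inequality for the subharmonic function $f_i-\cG b_i'$.
\end{itemize}
We apply this three times, shrinking the ball each time.

First, Bochner's formula gives $\Delta|dz_i|^2\geq2|\nabla^2z_i|^2-C\eps_i$. So
$$\cG|\nabla^2z_i|^2\leq C,\qquad |dz_i|\leq|dz|+o(1).$$

Second, let $\gamma_i$ be $dz_i$ minus its horizontal $(1,0)$ part. Then
$$\Delta|\gamma_i|^2\geq2|\nabla\gamma_i|^2-C\eps_i(1+|\nabla^2z_i|^2).$$
By (b), $\gamma_i\to0$ uniformly, and then by (a), $\cG|\nabla\gamma_i|^2\to0$ uniformly. The same holds for the form $\gamma_i'$ attached to $w_i$.

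Third, since $\nabla^2z_i$ is symmetric, it differs from a horizontal tensor of type $(2,0)$ by $O(|\nabla\gamma_i|+\eps_i)$. The metric contraction of two tensors of type $(2,0)$ vanishes. Therefore
$$|\Delta\,\omega_2(\nabla z_i,\nabla w_i)|\leq C(|\nabla\gamma_i|+|\nabla\gamma_i'|+\eps_i)(1+|\nabla^2z_i|+|\nabla^2w_i|).$$
By the Cauchy--Schwarz inequality, $\cG$ of the right side tends to $0$ uniformly. By (b), $\mathrm{Re}\,\omega_2(\nabla z_i,\nabla w_i)\geq|dz|^2-o(1)$ on $B(p_i,1)$. With the upper bounds on $dz_i$ and $dw_i$, this gives $|dz_i|\to|dz|$ uniformly there.

As $p$ is singular, the curvature is unbounded near $p_i$. Rescaling at points of almost maximal curvature in $B(p_i,1)$ gives a smooth nonflat $Y\in\mathcal X$. The rescaled $dz_i$ converge to horizontal harmonic $(1,0)$-forms of constant length $|dz|$, which are parallel by Bochner's formula. Together with the $\vartheta_a$, they give $k$ independent real parallel $1$-forms.
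\end{proof}

\begin{proof}[Proof of Proposition \ref{bound}]
Let $\R^k\times Y$ be given by Lemma \ref{split}. By the choice of $k$, $Y$ has no parallel vector field. So it is horizontal and stable under the $I_a$, and it is hyperk\"ahler. Its tangent cones at infinity are smooth away from the vertex, since otherwise a further tangent cone would be non-Euclidean and split off $\R^{k+1}$. The convergence to these cones is then smooth, so the curvature of $Y$ decays quadratically.

By (\ref{structure}), $\omega_a-\vartheta_b\wedge\vartheta_c$ is a smooth limit of exact forms, so its periods vanish. As the $\vartheta_a$ vanish along $Y$, the K\"ahler forms of $Y$ are exact. By Lemma \ref{exact}, $Y$ is Euclidean, a contradiction.
\end{proof}

\section{Behaviour at infinity}

From now on we fix a compact family $\mathcal K$ of integrable structures on $N$: either a smooth path, or a convergent sequence with its limit. We choose the metrics $g_H$ smoothly, respectively continuously, along $\mathcal K$. A constant is called \emph{uniform} if it depends neither on $H\in\mathcal K$ nor on a filling. A tensor is called \emph{flat} if it is smooth up to $N$ and vanishes there to infinite order.

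\subsection{Formal solutions}
The $\eta_a$ are the components of a $1$-form $\eta$ with values in an oriented Euclidean bundle $V$. Integrability means that $V$ has a metric connection $\nabla^V$ with $d^{\nabla^V}\eta(\xi_a,H)=0$.

Put $\rho=e^{-2r}$. We identify the tangent bundle of the collar with $\sT=\R\oplus V\oplus H$ through the frame $\partial_r$, $2\rho\,\xi_a$, $2\rho^{1/2}X_\mu$, where $(X_\mu)$ is an orthonormal frame of $H$. The dual coframe is written $dr,\theta_a,\theta^\mu$. The standard triple is
$$\omega^{st}_a=dr\wedge\theta_a+\theta_b\wedge\theta_c+\omega_a^H,\qquad \omega^H_a=\frac{1}{4\rho}\,d\eta_a|_H .$$
Modulo $O(e^{-r})$ we have the structure equations of the hyperbolic space,
\begin{equation}\label{model}
d\theta_a=2dr\wedge\theta_a+2\omega_a^H,\qquad d\theta^\mu=dr\wedge\theta^\mu .
\end{equation}

Call a tensor \emph{regular} if its components are smooth in $\rho^{1/2}$ and along $N$, with the parity in $\rho^{1/2}$ of their number of $H$-indices. An AHQK metric is regular, with the standard boundary value. This remains true when $\rho$, $\eta$ and $g_H$ are multiplied by the same positive function, so we may use our chosen $g_H$. By (\ref{model}), the connection and the curvature are regular and have their hyperbolic values on $N$, and $\nabla^2r$ tends to $\mathsf h$. The quaternionic bundle is an eigenbundle of the curvature operator, for an eigenvalue of multiplicity $3$ near $N$, so it is regular too. Thus
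\begin{equation}\label{form}
A=\nabla^V+2\theta+a,\qquad a\text{ regular},\quad a=O(e^{-r}).
\end{equation}
A \emph{formal solution} is a connection (\ref{form}) whose curvature is a section of $\cO$ up to a flat term.

\begin{lm}\label{formal}
Every $H\in\mathcal K$ has a formal solution, depending smoothly, respectively continuously, on $H$. It is unique up to flat terms, gauge transformations, and diffeomorphisms inducing the identity on $N$.
\end{lm}

\begin{proof}
For a section $u$ of $\cA^q$ over $N$ we have $D(e^{-kr}u)=e^{-kr}D_ku+O(e^{-(k+1)r})$, where $D_k$ is an algebraic complex computed in the hyperbolic space. For $v\in V\subset\sT$ we have $i_v\omega^{st}=-v\,dr-\theta\times v$. So, after projection, the connection term $2\theta$ acts as multiplication by $-2dr$. On forms with $\nu$ factors among $dr,\theta_a$ and $l$ horizontal factors, (\ref{model}) then gives
$$D_k=(2\nu+l-2-k)\,\sigma/\sqrt2+(\text{a term raising }l\text{ by }2).$$
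For $\nu=2$ we have $\sigma=0$. For $\nu\leq1$, the coefficient is nonzero if $q\leq2\leq k$, and also if $q\leq1\leq k$. Filtering by $l$ and using (\ref{symbol}), we see that $D_k$ is exact in degree $2$ for $k\geq2$, and in degree $1$ for $k\geq1$. It preserves the parity of $l$.

Write $F_A=4\omega+n$, with $\omega\in\cO$ and $n$ in the bundle $\cA^2$ of $\omega^{st}$. For $a=0$, integrability gives $F_A=4\omega^{st}+O(e^{-2r})$. Suppose that $n=e^{-kr}\beta+O(e^{-(k+1)r})$ with $k\geq2$. By (\ref{bianchi}), $D_k\beta=0$, so $\beta=D_k\alpha$, where we take $\alpha$ of least norm. Subtracting $e^{-kr}\alpha$ from $A$ improves the error by one order. Borel's lemma, with parameters, gives existence.

If two formal solutions differ by $e^{-kr}\alpha+O(e^{-(k+1)r})$ with $k\geq1$, then $D_k\pi\alpha=0$, so $\pi\alpha=D_kf$. To leading order the difference is $d_A(e^{-kr}f)+i_XF_A$, with $X$ regular and $O(e^{-kr})$. A gauge transformation and the flow of $X$ remove it. We conclude again by Borel's lemma.
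\end{proof}

By Lemma \ref{conn}, the metric of a formal solution is Einstein up to a flat term.

We also need \emph{normal coordinates}, in which $g=dr^2+g_r$. After division by $\rho$, the equation $|d(r+f)|^2=1$ with $f|_N=0$ is a noncharacteristic Cauchy problem, and its characteristics are transverse to $N$. They give these coordinates. The construction only involves ordinary differential equations. So it depends differentiably on the metric, and it loses a bounded number of derivatives and of orders of contact along $N$.

Let $(A^0,g^0)$ be the formal solution for $H\in\mathcal K$, in normal coordinates on $\{r\geq r_0\}$. We take $r_0$ so large that $\nabla^2r\geq\frac12g^0$ on the level sets.

\subsection{A uniform collar}
Let $\cD=d^\nabla+(d^\nabla)^*$ act on tensor-valued forms, for the metric $g^0$.

\begin{lm}\label{carleman}
There is a uniform $C$ such that, if $\psi=\psi(r)$ satisfies $\psi'\geq\kappa_0\geq C$ and $|\psi''|\leq1$, then for $u,v$ compactly supported in $\{r>r_0\}$,
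$$\kappa_0\|e^\psi u\|^2\leq C\|e^\psi\cD u\|^2,\qquad \kappa_0\|e^\psi v\|^2\leq C\|e^\psi\nabla_{\partial_r}v\|^2 .$$
\end{lm}

\begin{proof}
Bounded terms of order zero may be ignored. Let $\partial$ be the skew-adjoint part of $\nabla_{\partial_r}$. The second inequality follows from $\langle(\partial-\psi')w,w\rangle\leq-\kappa_0\|w\|^2$.

After Clifford multiplication by $dr$, $\cD$ becomes $\partial+\cB$, where $\cB=\sum\gamma_i\nabla_i+O(1)$ is a selfadjoint Dirac operator on the level sets. For $w=e^\psi u$,
$$\|(\partial+\cB-\psi')w\|^2=\|\partial w\|^2+\|(\cB-\psi')w\|^2+\langle\mathcal Cw,w\rangle,$$
where $\mathcal C=[\cB-\psi',\partial]=\sum(\nabla^2r)_{ij}\gamma_i\nabla_j+O(1)$. The symbol of $\cB\mathcal C+\mathcal C\cB$ is the scalar $2\nabla^2r$, which is positive. So on each level set, with $\nabla'$ the tangential derivative,
\begin{align*}
\psi'\langle\mathcal Cw,w\rangle&=\langle\mathcal Cw,\cB w\rangle-\langle\mathcal Cw,(\cB-\psi')w\rangle\\
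&\geq c\|\nabla'w\|^2-C\|w\|^2-C\|(\cB-\psi')w\|^2 .
\end{align*}
Also $\psi'\|w\|\leq C\|\nabla'w\|+C\|w\|+\|(\cB-\psi')w\|$. For large $\psi'$ these give $\|(\cB-\psi')w\|^2+\langle\mathcal Cw,w\rangle\geq c'\psi'\|w\|^2$. Integrate in $r$.
\end{proof}

\begin{prop}\label{collar}
There are uniform constants $\kappa_1,r_1$ with the following property. Let $M$ be compact with boundary $N$. Let $g$ be a quaternionic-K\"ahler metric on its interior such that $g-g^0$ and its first ten derivatives are $O(e^{-\kappa_1r})$. Then the normal coordinates of $g$ embed $\{r\geq r_1-2\}$ in $M$. In these coordinates and in a suitable gauge, $g-g^0$ and $A-A^0$ are flat, with uniform bounds
$$|\nabla^l(g-g^0)|+|\nabla^l(A-A^0)|\leq C_{\kappa,l}\,e^{-\kappa r}\qquad\text{for all }\kappa,l .$$
In particular, $g$ is a filling of $H$.
\end{prop}

No uniformity is required in the hypothesis. By Lemma \ref{formal}, the proposition applies to every filling of $H$.

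\begin{proof}
\emph{The equations.} Continuing the normal geodesics gives a map $j:\{r\geq r_0\}\to M$. Identify $j^*TM$ with $\sT$ by parallel transport from infinity, and let $e_0\in\sT$ correspond to $\partial_r$. We obtain a $\sT$-valued $1$-form $\varpi=dj$ and a connection $\Gamma$ on $\sT$. The curvature $\sR$ of $g$ and its covariant derivative $\sR'$ become tensors on $\sT$. The structure equations give
$$\partial_r\varpi=d^\Gamma e_0,\qquad \partial_r\Gamma=\sR(e_0,\varpi).$$
Do the same for $g^0$, and put $u=\sR-\sR^0$ and $v=(\varpi-\varpi^0,\Gamma-\Gamma^0)$, measured with $g^0$. The curvature of an Einstein metric is closed and coclosed. Hence
\begin{equation}\label{system}
\cD u=\sR*v+\sR'*v+\mathsf E,\qquad \nabla_{\partial_r}v=1*v+\sR*v+1*u ,
\end{equation}
where $*$ denotes contractions with uniformly bounded smooth coefficients, and $\mathsf E=-\cD\sR^0$ is uniformly flat. By taking $\kappa_1$ large we ensure that $u$ and $v$ decay at any prescribed exponential rate.

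\emph{The embedded region.} Fix a small uniform $\eps_1$. Let $s\geq r_0$ be the least number such that $|v|\leq\eps_1$ on $\{r\geq s\}$. There $j$ is a local diffeomorphism with strictly convex level sets.

We claim that $j$ is injective on $\{r>s\}$. Otherwise let $s'>s$ be least such that it is injective on $\{r>s'\}$. Since $j$ is proper, there are distinct points $y,y'$ with the same image and $s'=r(y)\leq r(y')$. Take a geodesic through $j(y)$ tangent to both level sets. Its lifts at $y$ and $y'$ both enter $\{r>s'\}$, a contradiction.

Proposition \ref{bound} now bounds the curvature of $g$ and all its derivatives uniformly on $\{r\geq s\}$. In particular $u$ is uniformly bounded and Lipschitz there.

\emph{Decay.} Let $\zeta(r)$ increase from $0$ to $1$ on $[s,s+1]$. Fix $\Lambda$ such that $e^{-\Lambda d(y,\cdot)}$ is uniformly square integrable, where $d$ is the distance of $g^0$. Apply Lemma \ref{carleman} to $\zeta e^{-\Lambda d(y,\cdot)}(u,v)$. For a uniform $\kappa_0$, the terms in $u,v$ on the right of (\ref{system}) are absorbed, and so are those coming from $\Lambda$.

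Given $\kappa\geq\kappa_0$, use a concave weight equal to $\kappa(r-s-1)$ on a long interval and of slope $\kappa_0$ at infinity. This is legitimate if $\kappa_1$ is large compared with $\kappa_0$. Letting the interval grow, we obtain for $r(y)\geq s+2$
\begin{equation}\label{decay}
\|(u,v)\|_{L^2(B(y,1))}\leq(C+C_\kappa e^{-s})\,e^{-\kappa(r(y)-s-2)} .
\end{equation}
Here $C$ comes from $d\zeta$ and does not depend on $\kappa$, while $C_\kappa$ comes from $\mathsf E$. The Lipschitz bound, and Gronwall's lemma along the ray from $y$, give
\begin{equation}\label{point}
|u(y)|\leq C\|u\|_{L^2(B(y,1))}^{1/(2m+1)},\qquad |v(y)|\leq C\int_{r(y)}^\infty e^{C(r-r(y))}|u|\,dr .
\end{equation}
The second inequality holds whenever $r(y)\geq s$.

\emph{The bound on $s$.} Suppose that $s_i\to\infty$ for a sequence of metrics, and choose $y_i$ with $r(y_i)=s_i$ and $|v(y_i)|=\eps_1$. By (\ref{decay}) and (\ref{point}), $e^{\kappa(r-s_i)}u\to0$ uniformly on $\{r\geq s_i+3\}$, for every $\kappa$. By Proposition \ref{bound}, the manifolds pointed at $j(y_i)$ subconverge smoothly to a complete quaternionic-K\"ahler manifold. Its tensor $W$ vanishes on an open set, hence everywhere by analyticity. So the limit is locally symmetric, and $u\to0$ also on the part $[s_i,s_i+3]$ of the ray from $y_i$. Now (\ref{point}) gives $v(y_i)\to0$, a contradiction.

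Thus $s$ is uniformly bounded, and $|u|+|v|\leq C_\kappa e^{-\kappa r}$ for all $\kappa$.

\emph{Derivatives.} Since all covariant derivatives of the curvature of $g$ are bounded, the coefficients $\sR,\sR'$ of (\ref{system}) have one more bounded derivative than $v$. By interpolation, $u$ decays faster than any exponential in $C^{0,1/2}$. If this holds in $C^{l,1/2}$, then integrating the second equation from infinity gives the same for $v$, and Schauder estimates for the first give it for $u$ in $C^{l+1,1/2}$. By induction $u$ and $v$ are uniformly flat. Finally, $g$ is determined by $\varpi$, and $A$ is induced by $\Gamma$. The same holds for $g^0$ and, up to a flat term, for $A^0$.
\end{proof}

\subsection{Uniqueness}

\begin{prop}\label{unique}
Two AHQK metrics with the same conformal infinity $H\in\mathcal K$ are isometric near $N$, by a map inducing the identity on $N$. If both are fillings, any isometry between neighbourhoods of $N$ extends to the whole manifolds.
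\end{prop}

\begin{proof}
By Lemma \ref{formal}, we may assume that the metrics differ by a flat term in normal coordinates. Repeat the proof of (\ref{decay}) for large $s$, with one of them in place of $g^0$. Then $\mathsf E=0$, and letting $\kappa\to\infty$ shows that they coincide near $N$.

Next, $\pi_1(N)\to\pi_1(M)$ is onto for any filling (compare \cite{KLZ08}). Otherwise, consider the covering associated with the image. It contains a copy of the collar, and the complement of that copy also has infinite volume. Let $f$ be equal to $1$ far out in the copy and to $0$ outside it, so that $df$ has compact support. By Lemma \ref{weitz}(i) and Bochner's formula, the Hodge Laplacian on $1$-forms is at least $12m-4(m+2)>0$. Hence $df=df'$ with $f'\in L^2$. Then $f-f'$ is constant, which is impossible.

The universal covers of two fillings are complete and analytic, so a local isometry between them extends to a global one. The extension is equivariant under $\pi_1(N)$, and therefore descends.
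\end{proof}

\section{Small deformations}

We enlarge $r_1$ so that the condition on $\nabla^2r$ in Lemma \ref{weitz}(iii) holds on $\{r\geq r_1\}$ in every filling. Fix $\psi=\chi(r)$ as in that lemma, zero outside $\{r>r_1+1\}$ and of slope $\kappa_1$ at infinity. We are free to increase $\kappa_1$. Fix also a cutoff $\zeta(r)$, zero outside $\{r>r_1+1\}$ and equal to $1$ for $r\geq r_1+2$.

Let $(M,A)$ be a filling of $H\in\mathcal K$, in the coordinates of Proposition \ref{collar}. For $H'\in\mathcal K$ near $H$, identify the two bundles $V$ and put
$$B=A+\zeta\,(A^0_{H'}-A^0_H).$$
If $\mathcal K$ is a path and $H=H_{t_0}$, put $\beta=\pi d_A\dot B$, where the dot is the $t$-derivative at $t_0$. By Proposition \ref{collar}, $\beta$ is uniformly flat.

\begin{prop}\label{open}
For $H'$ close enough to $H$, there is a $1$-form $a$ such that $B+a$ defines a filling of $H'$ on $M$.

Along a path, every sequence $t\to t_0$ has a subsequence on which $a/(t-t_0)$ converges, in $C^{12}$ up to the boundary, to a section $\phi$ of $\cA^1$ with
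\begin{equation}\label{phi}
D\phi=-\beta,\qquad D^*(e^{2\psi}\phi)=0,\qquad \|e^\psi\phi\|\leq\|e^\psi\beta\| .
\end{equation}
\end{prop}

\begin{proof}
In this proof the constants may depend on $(M,A)$, but not on $H'$. Fix $k=4m+20$.

\emph{The approximate solution.} In the frames attached to $H'$, the components of $F_B$ depend continuously on $H'$, with all derivatives, up to the boundary. Projecting onto $\cO$, we write $F_B=4\omega'+n$. The metric of $\omega'$ is complete and has bounded geometry. The error $n$ is flat, and it vanishes for $H'=H$. We use the bundles $\cA^q$, the operator $D=\pi d_B$ and the norms $\|u\|_l=\|e^\psi u\|_{H^l}$ defined by $\omega'$. Then $\eps=\|n\|_{2k}$ tends to $0$ as $H'\to H$, and $\eps=O(|t-t_0|)$ along a path.

By Lemma \ref{conn}, a modification of the Levi-Civita connection of size $O(\eps)$ makes $\omega'$ parallel, and its curvature is (\ref{curv}) up to $O(\eps)$. So $D^2$ is an operator of order at most $2$ with coefficients $O(\eps)$ in $C^k$. For the same reason, the integrated identity (\ref{basic}) holds up to $O(\eps)\|u\|^2_{H^1}$. By G\aa rding's inequality, for $H'$ close to $H$,
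\begin{equation}\label{gap}
\|u\|^2\leq\|D_\psi u\|^2+\|D_\psi^*u\|^2\qquad\text{on }H^1(\cA^2).
\end{equation}

\emph{The linear equation.} By (\ref{gap}), $\Box=D_\psi D_\psi^*+D_\psi^*D_\psi$ has a bounded inverse $H^k\to H^{k+2}$ on $\cA^2$. For a section $b$ of $\cA^2$, put $w=\Box^{-1}(e^\psi b)$ and $Tb=e^{-\psi}D_\psi^*w$. The section $u=e^\psi(b-DTb)=D_\psi^*D_\psi w$ satisfies
$$D_\psi u=e^\psi Db-D_\psi^2D_\psi^*w,\qquad D_\psi^*u=(D_\psi^*)^2D_\psi w .$$
So (\ref{gap}) and elliptic estimates give
\begin{equation}\label{homotopy}
\|Tb\|_{k+1}\leq C\|b\|_k,\qquad \|b-DTb\|_k\leq C(\|Db\|_{k-1}+\eps\|b\|_k).
\end{equation}
Moreover $\|e^\psi Tb\|\leq\|e^\psi b\|$.

\emph{The iteration.} For a small section $a$ of $\cA^1$, there is a unique small $\cN(a)\in\cA^2$ with $F_{B+a}-\cN(a)\in\cO$. It has the form
$$\cN(a)=\pi\gamma+Q(\gamma),\qquad \gamma=n+d_Ba+\tfrac12[a\wedge a],$$
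where $Q$ is smooth and vanishes to second order. Let $\pi'$ be the projection attached to the triple $F_{B+a}-\cN(a)$. By (\ref{bianchi}),
$$D\cN(a)=(\pi-\pi')d_B\cN(a)-\pi'[a\wedge\cN(a)].$$
Our spaces are algebras, since $\psi\geq0$. Hence
$$\|D\cN(a)\|_{k-1}\leq C(\eps+\|a\|_{k+1})\|\cN(a)\|_k .$$

Define $a_0=0$ and $a_{i+1}=a_i-T\cN(a_i)$. The last inequality and (\ref{homotopy}) give
$$\|\cN(a_{i+1})\|_k\leq C\big(\eps+\|a_i\|_{k+1}+\|\cN(a_i)\|_k\big)\|\cN(a_i)\|_k .$$
For small $\eps$, induction gives $\|\cN(a_i)\|_k\leq(C'\eps)^{i+1}$. So the $a_i$ converge to a solution of $\cN(a)=0$, and $a=-T\cN(0)+O(\eps^2)$. By Lemma \ref{conn} and Proposition \ref{collar}, $B+a$ defines a filling of $H'$.

Along a path, $\|a\|_{k+1}=O(|t-t_0|)$. For large $\kappa_1$, the Sobolev embedding and Ascoli's theorem give the convergent subsequence. We have $\cN(0)/(t-t_0)\to\beta$. The first equation of (\ref{phi}) is then the linearization of $\cN(a)=0$. The second holds because $(D_\psi^*)^2=O(\eps)$. The inequality follows from the $L^2$ bound on $T$ and Fatou's lemma.
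\end{proof}

\section{Deformations along a path}

Now $\mathcal K$ is a smooth path. We first bound the variation $\phi$ without using any information on the interior of the filling.

\subsection{The size of the variation}
Let $M'=M\setminus\{r>r_1+1\}$. By (\ref{phi}) and Lemma \ref{weitz}(ii), we have uniformly
\begin{equation}\label{H1}
\|\phi\|+\|\nabla\phi\|\leq C,\qquad \nabla^*\nabla\phi+(4m-16)\phi=0\ \text{ on }M'.
\end{equation}
By interior estimates, $\phi$ and its derivatives are uniformly $O(e^{-\kappa_1r})$ on $\{r\geq r_1-1\}$.

\begin{lm}\label{average}
There is a uniform $C$ such that, for all $x\in M'$,
$$\int_{B(x,1)}|\nabla\phi|^2\leq C\vol B(x,1).$$
\end{lm}

\begin{proof}
Let $d_x$ be the distance from $x$ to $\{r=r_1\}$. Volume comparison gives
$$\vol B(x,1)\geq ce^{-2\lambda d_x},\qquad \lambda^2=(4m-1)(m+2).$$
If $d_x\leq2$ we conclude by (\ref{H1}). So assume $d_x>2$.

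If $m\geq4$, then $\Delta|\phi|^2\geq2|\nabla\phi|^2$ on $M'$. By the maximum principle $\phi$ is uniformly bounded. Integration against a cutoff gives $\int_{B(x,1)}|\nabla\phi|^2\leq C\vol B(x,2)$, which suffices.

If $m=2$ or $3$, let $f=\zeta_0e^{-\lambda d(x,\cdot)}$, where the cutoff $\zeta_0$ is supported in $M'$ and equals $1$ outside $\{r>r_1\}$. Then (\ref{H1}) gives
$$\|\nabla(f\phi)\|^2+(4m-16)\|f\phi\|^2=\int|df|^2|\phi|^2\leq\lambda^2\|f\phi\|^2+Ce^{-2\lambda d_x}.$$
By Lemma \ref{weitz}(i), the left side is at least $(24m-16)\|f\phi\|^2$. Now $24m-16>\lambda^2$, since $32>28$ and $56>55$. So $\|f\phi\|^2$, and then $\|\nabla(f\phi)\|^2$, are at most $Ce^{-2\lambda d_x}$. The lemma follows.
\end{proof}

\subsection{The heat trace}
A bound on local averages does not directly control the variation of distances. It does control the variation of $\Theta=\mathrm{Tr}\,e^{\Delta}$, and $\Theta$ bounds the diameter.

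\begin{lm}\label{heat}
Let $(X,g)$ be closed and connected, with $\Ric\geq-\Lambda$. There is $C=C(\dim X,\Lambda)$ such that $\mathrm{diam}\,X\leq C\Theta$, and such that the derivative of $\Theta$ in the direction of a symmetric tensor $h$ satisfies
$$|\dot\Theta|\leq C\,\Theta\,\sup_x\frac1{\vol B(x,1)}\int_{B(x,1)}|h| .$$
\end{lm}

\begin{proof}
Let $x_1,\dots,x_\ell$ be a maximal set of points at mutual distance at least $1$. The functions $(\frac12-d(x_i,\cdot))_+$ live on disjoint balls. By volume doubling, their Rayleigh quotients are at most $C$. So there are $\ell$ eigenvalues below $C$, and $\ell\leq C\Theta$. The balls $B(x_i,1)$ cover $X$, so $\mathrm{diam}\,X\leq2\ell$.

Let $u_j$ be orthonormal eigenfunctions, with eigenvalues $\lambda_j$. The first variation of the eigenvalues gives
$$\dot\Theta=\sum_je^{-\lambda_j}\int\Big(h(\nabla u_j,\nabla u_j)-\tfrac12\mathrm{tr}\,h\,(|du_j|^2-\lambda_ju_j^2)\Big).$$
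Let $p_s$ be the heat kernel. The $du_j/\sqrt{\lambda_j}$ with $\lambda_j>0$ are orthonormal eigenforms of the Hodge Laplacian. By Bochner's formula and Kato's inequality, the heat kernel on $1$-forms is dominated by $e^{\Lambda s}p_s$. Since $\lambda e^{-\lambda}\leq e^{-\lambda/2}$, we get
$$\sum_je^{-\lambda_j}(|du_j|^2+\lambda_ju_j^2)(x)\leq Cp_{1/2}(x,x)\leq\frac{C}{\vol B(x,1)},$$
the last step being the Li--Yau bound \cite{LY86}. Integrate over each of the $\ell$ balls $B(x_i,1)$ and use volume doubling.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Uniqueness, and agreement with the analytic germ, follow from Proposition \ref{unique}. Proposition \ref{open}, applied to convergent sequences, shows that having a filling on a given manifold is an open condition in the $C^\infty$ topology. So it is enough to prove that if $H_t$ has a filling for all $t<T$, then $H_T$ has one. The diffeomorphism type is then locally constant, by openness and uniqueness.

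For $t<T$, take the part $M'$ of the filling, in the coordinates of Proposition \ref{collar}. On $\{r_1\leq r\leq r_1+1\}$, interpolate with a fixed cutoff between $g_t$ and a fixed product metric. Let $X_t$ be the double of the resulting manifold. It has a uniform lower Ricci bound. By Proposition \ref{unique} and its proof, its isometry class depends only on $t$. Let $\Theta(t)$ be its heat trace.

Fix $t_0<T$ and describe the nearby fillings by Proposition \ref{open}. Along a subsequence as in that proposition, the metrics have a first variation $h_0$. On $M'$ we have $4\dot\omega=d_A\phi$, so $|h_0|\leq C|\nabla\phi|$. On $\{r\geq r_1-1\}$, the tensor $h_0-\dot g^0$ and its derivatives are uniformly $O(e^{-\kappa_1r})$, and $\dot g^0(\partial_r,\cdot)=0$.

We must also account for the change of normal coordinates. Their variation is the decaying vector field $Z=f\partial_r+Z'$, with $Z'$ tangent to the level sets, which solves
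$$2\partial_rf=-h_0(\partial_r,\partial_r),\qquad g([\partial_r,Z'],\cdot)=-h_0(\partial_r,\cdot)-df\ \text{ on }\ker dr .$$
Integration from infinity bounds $Z$ uniformly in $C^1$ on $\{r\geq r_1-1\}$. We cut off the change of coordinates between $r_1-1$ and $r_1$. The first variation $h$ of the metric of $X_t$ then satisfies $|h|\leq C(1+|\nabla\phi|)$. By Lemma \ref{average}, and by (\ref{H1}) for the balls near the collar, its averages over unit balls are uniformly bounded. Lemma \ref{heat} gives
$$\limsup_{t\to t_0}\frac{|\Theta(t)-\Theta(t_0)|}{|t-t_0|}\leq C\,\Theta(t_0),$$
with $C$ independent of $t_0$. So $\log\Theta$ is Lipschitz on $[0,T)$, and the diameter of $X_t$ is bounded.

Every point of $M'$ is thus at bounded distance from the uniform collar. By volume comparison its unit ball has volume bounded below, and by Proposition \ref{bound} the curvature and all its derivatives are bounded. Hence, as $t\to T$, the fillings subconverge smoothly to a complete quaternionic-K\"ahler manifold. By Proposition \ref{collar}, the limit contains a collar on which the metric differs from the formal solution for $H_T$ by a flat term. The complement of this collar is bounded. So the limit is a filling of $H_T$. \qed

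\medskip
Corollary \ref{sphere} is the case where $g_0$ is the hyperbolic metric.

\subsection{Proof of Corollary \ref{sasaki}}
On a $3$-Sasakian manifold with metric $g'_H+\sum\eta_a^2$, one has $d\eta_a=2g'_H(I_a\cdot,\cdot)+2\eta_b\wedge\eta_c$. So the structure is integrable. On $N\times(0,\infty)$, the connection $A=2\sinh^2\!r\;\eta$ satisfies $F_A=4\omega$ for the well-known metric
$$g=dr^2+\sinh^2r\;g'_H+\sinh^2r\cosh^2r\,\textstyle\sum_a\eta_a^2 ,$$
which is AHQK with $\rho=1/(2\sinh^2r)$.

Suppose that there is a filling $M$. By Proposition \ref{unique}, it agrees with $g$ for large $r$. Continuing the radial geodesics gives a map $j:N\times[0,\infty)\to M$, and by analyticity the pulled back metric is $g$ everywhere. So $j(\cdot,0)$ is a constant $o$, and $y\mapsto\partial_rj(y,0)$ is a local isometry from $N$ to the unit sphere of $T_oM$. It is a covering, so $N$ is the round sphere.

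For any other $N$ there is therefore no filling, and by Theorem \ref{main} the same holds throughout the deformation class. \qed

\subsection{Concluding remarks}
Corollary \ref{sasaki} applies for instance to $\R P^7$ and to the simply connected manifold $SU(3)/U(1)$. So the existence of one filling in the deformation class cannot be dropped from the hypotheses of Theorem \ref{main}.

Three questions are not settled here. We do not know whether every integrable structure on $\mathbb{S}^7$ lies, up to diffeomorphism, in the deformation class of $H^{can}$. Our diameter bound uses a path, so we have not shown that an arbitrary limit of structures with fillings has a filling. Finally, the $3$-Sasakian germ closes up with one conical point, and one may ask whether every germ closes up once singularities and ends of finite volume are allowed.

\end{document}
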